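# The Lin–Ni conjecture holds exactly for mean convex domains in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin and Ni asked whether the Neumann problem for $-\Delta u+\lambda u=u^{(n+2)/(n-2)}$ on a smooth bounded domain has only the constant positive solution when $\lambda>0$ is small. We answer the question for every domain. The answer is yes if $n=3$ and the boundary has nonnegative mean curvature. In every other case there are infinitely many positive solutions for each $\lambda>0$. These solutions come from the barycenter technique, and no symmetry is needed.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a smooth bounded domain with outer normal $\nu$. Let $H$ be the mean curvature of $\partial\Omega$, normalized to be $1$ for the unit ball. Put $s=\frac{2n}{n-2}$ and consider
$$-\Delta u+\lambda u=u^{s-1},\quad u>0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
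For subcritical exponents, Lin, Ni and Takagi [LNT] proved that all solutions are constant when $\lambda>0$ is small. The *Lin–Ni conjecture* [LN] asserts the same for (1.1). Radial solutions in balls were studied in [AY, BKP]. For general solutions, the best previous results are the following.

* The conjecture is true for convex domains in $\mathbb R^3$ (Zhu [Z], Wei–Xu [WX]).
* It is true among solutions with a prescribed energy bound if $H>0$ and either $n=3$ or $n\ge7$ (Druet–Robert–Wei [DRW]).
* It is false for all domains if $n=5$ (Rey–Wei [RW]) or $n=4,6$ (Wei–Xu–Yang [WXY]). These constructions require $\lambda\to0$.
* For every $\lambda>0$ there are infinitely many solutions in certain *symmetric* domains: nonconvex ones for $n\ge3$, and a class containing balls for $n\ge4$ (Wang–Wei–Yan [WWY1, WWY2]).

This leaves open general domains for $n\ge7$ and general nonconvex domains for $n=3$. We settle all cases.

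**Theorem A.** *Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a smooth bounded domain.*

1. *If $n=3$ and $H\ge0$ on $\partial\Omega$, there is $\lambda_0>0$ such that every solution of (1.1) with $0<\lambda<\lambda_0$ is constant.*
2. *In all other cases, and for every $\lambda>0$, problem (1.1) has a sequence of solutions with $\max u_j\to\infty$.*

Part 2 is new also for $n=4,5,6$, since it gives infinitely many solutions for each fixed $\lambda$. It is a special case of the next theorem.

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge3$, with possibly empty boundary. Let $q\in C^\infty(M)$ and $\beta\in C^\infty(\partial M)$, and suppose that
$$Q(u)=\int_M(|\nabla u|^2+qu^2)+\int_{\partial M}\beta u^2$$
is coercive on $H^1(M)$. Consider
$$-\Delta u+qu=u^{s-1},\quad u>0\ \text{ in }M,\qquad \partial_\nu u+\beta u=0\ \text{ on }\partial M. \tag{1.2}$$

**Theorem B.** *Assume one of the following.*

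* **(I)** *$n\ge4$ and $q>\frac{n-2}{4(n-1)}\mathrm{Scal}_g$ at some interior point $x_0$.*
* **(B)** *$\beta>\frac{n-2}{2}H$ at some point $x_0\in\partial M$.*

*Then (1.2) has a sequence of solutions $u_j$ with pairwise distinct energies $\int u_j^s$ and with $\max u_j\to\infty$.*

On closed manifolds, Chen and Ma [CM] recently proved the existence of one solution, answering a question of Bahri and Brezis [BB]. Infinitely many solutions were known on round spheres with symmetric potentials [CWY, VW]. In the opposite direction, Druet [D] proved compactness when $q<\frac{n-2}{4(n-1)}\mathrm{Scal}_g$ everywhere. Unlike the symmetric constructions, our argument does not show that the energies are unbounded.

**Method and credit.** We start from the barycenter technique of Bahri and Coron [BC], as used by Mayer and Ndiaye [MN] for the fractional Yamabe problem. Its key idea is that the interaction of many bubbles pushes the energy below a quantized level, whatever the sign of the self-energy of one bubble.

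We place $k$ bubbles on a one-dimensional fibre of a piecewise linear map. We then intersect this family, modulo 2, with a set of functions having $k$ equal local masses. This scheme is that of Chen and Ma [CM], who use it on closed manifolds of dimension $n\ge6$. The tree configurations in Section 4 come from Gromov's Borsuk–Ulam argument [Gr].

We add three things to the scheme.

* The energy barrier is proved down to dimension four for interior bubbles, and down to dimension three for boundary bubbles.
* The test functions are built from weighted eigenfunctions, so that bubbles may run into the boundary.
* The min-max levels lie strictly above multiples of the half-bubble energy, by amounts tending to zero. This forces infinitely many solutions.

Part 1 of Theorem A is proved independently in Section 8, by a blow-up argument in the tradition of [LZ, Z].

## 2. Notation and tools

Let $S$ be the sharp constant in $S\|v\|_s^2\le\|\nabla v\|_2^2$ on $\mathbb R^n$. Put
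$$U_\varepsilon(x)=c_n\Big(\frac{\varepsilon}{\varepsilon^2+|x|^2}\Big)^{\frac{n-2}2},\qquad \|U_\varepsilon\|_s=1,\qquad -\Delta U_\varepsilon=SU_\varepsilon^{s-1}.$$
Besides standard elliptic theory, we use the following results.

**(T1)** [CGS] The positive solutions of $-\Delta V=V^{s-1}$ on $\mathbb R^n$ are the functions $S^{1/(s-2)}U_\varepsilon(\cdot-b)$. They satisfy $\int V^s=S^{n/2}$.

**(T2)** [BE] There is $c>0$ such that, for all $v\in\dot H^1(\mathbb R^n)$,
$$\|\nabla v\|_2^2-S\|v\|_s^2\ge c\inf_{A,\varepsilon,b}\|\nabla(v-AU_\varepsilon(\cdot-b))\|_2^2 .$$

**(T3)** [L, LPT] Let $u_j\rightharpoonup u$ in $H^1(M)$. Along a subsequence, in the sense of measures,
$$|u_j-u|^s\to\sum_x\mu_x\delta_x,\qquad |u_j|^s\to|u|^s+\sum_x\mu_x\delta_x,\qquad |\nabla u_j|^2\to\pi,$$
with $\pi(\{x\})\ge S_x\mu_x^{2/s}$. Here $S_x=S$ at interior points and $S_x=2^{-2/n}S$ at boundary points.

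**(T4)** [So, Ge] A bounded sequence $y_j$ in $\dot H^1(\mathbb R^n)$ has a subsequence with $\lim\int|y_j|^s=\sum_l\int|V_l|^s$. Each $V_l$ is a nonzero weak limit of rescalings $\varepsilon_j^{(n-2)/2}y_j(b_j+\varepsilon_j\,\cdot)$, with parameters depending on $l$.

Sections 3–7 prove Theorem B. Its hypotheses and conclusion are conformally invariant. After a conformal change we may therefore assume:

* in case (I), $\mathrm{Ric}(x_0)=0$ and $q(x_0)>0$;
* in case (B), $H(x_0)=0$ and $\beta(x_0)>0$.

We treat the two cases together by setting
$$(N,\vartheta,\alpha)=(M,1,2)\ \text{ in case (I)},\qquad (N,\vartheta,\alpha)=(\partial M,\tfrac12,1)\ \text{ in case (B)}.$$
Let $d=\dim N\ge2$, $N^\circ=N\setminus\partial N$ and $S_*=\vartheta^{2/n}S$.

Embed $M$ in a closed Riemannian $n$-manifold and use the distance of that manifold. Balls $B(a,r)$ are intersected with $M$. On the compact space $\operatorname{Prob}(M)$ of probability measures, weak convergence is metrized by
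$$W(\mu,\mu')=\sup\Big\{\int\zeta\,d(\mu-\mu'):\operatorname{Lip}\zeta\le1\Big\}.$$
Finally, put
$$\Sigma=\Big\{u\in H^1(M):\int u_+^s=1\Big\},\qquad E(u)=\Big(\frac{Q(u)}S\Big)^{n/2},\qquad \mu_u=u_+^s\,dv_g .$$
Thus $E(u)=k\vartheta$ means $Q(u)=k^{2/n}S_*$.

## 3. The cost of one bubble

**Lemma 3.1.** *There are a neighbourhood $O$ of $x_0$ in $N^\circ$ and $R_0>0$ with the following property. Let $p\in O$ and $0<R\le R_0$. Let $v_j\in H^1(M)$ vanish outside $B(p,R)$ and satisfy*
$$\|v_j\|_s=1,\qquad |v_j|^s\to\delta_p,\qquad Q(v_j)\to S_*.$$
*Then $Q(v_j)-S_*=D_j^2$ with $D_j>0$ for large $j$, and*
$$\|v_j\|_2+\|v_j\|_{L^s(M\setminus B(p,R/2))}=O(D_j),\qquad \int|v_j|^{s-1}=o(D_j).$$

*Proof.* For $a\in N$ near $x_0$ we use charts centred at $a$ and depending smoothly on $a$. In case (I) these are normal coordinates. In case (B) they are Fermi coordinates, and we extend functions evenly across $\{x_n=0\}$.

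*Step 1: choice of the centre.* We have $v_j\rightharpoonup0$, so (T3) gives $|\nabla v_j|^2\to S_*\delta_p$. Hence, in any charts whose centres tend to $p$, the sequence $v_j$ is minimizing for the Euclidean Sobolev quotient.

In the chart at $p$, (T2) gives $v_j=A_jU_{\varepsilon_j}(\cdot-b_j)+o(1)$ in $\dot H^1$, with $\varepsilon_j\to0$ and $b_j\to0$. In case (B), evenness forces $(b_j)_n=o(\varepsilon_j)$, so we may take $(b_j)_n=0$.

Let $a_j\in N$ be the point with coordinates $b_j$, and pass to the chart at $a_j$. The transition maps tend to the identity in $C^1$. So in the new chart $\varepsilon_j^{(n-2)/2}v_j(\varepsilon_j\cdot)-A_jU_1\to0$ in $L^s_{\rm loc}$. Apply (T2) in the new chart and drop the index $j$. We obtain
$$v=V+\phi,\qquad V=AU_\varepsilon(\cdot-b),\qquad |A|\asymp1,\quad \varepsilon\to0,\quad b=o(\varepsilon),\quad t:=\|\nabla\phi\|_{L^2(\mathbb R^n)}\to0,$$
and
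$$\int_{\mathbb B}|\nabla v|^2dx\ge S_*\Big(\int_{\mathbb B}|v|^sdx\Big)^{2/s}+ct^2. \tag{3.1}$$
Here $\mathbb B=\{|x|<2R\}$ in case (I), and $\mathbb B$ is the upper half of this ball in case (B).

Put $\varrho=(\varepsilon^2+|x|^2)^{1/2}$ and $\omega^2=\int_{\mathbb B}\varrho^{\alpha-2}V^2dx$. Then $\omega\to0$ and
$$|V|\asymp\varepsilon^{\frac{n-2}2}\varrho^{2-n},\qquad |\nabla V|\le C|V|/\varrho,\qquad |V|^{s-2}\le C\varrho^{-2}. \tag{3.2}$$
In Steps 2 and 3 the constants $c,C$ do not depend on $O$ or $R$. The letter $\kappa$ denotes quantities that become arbitrarily small when $O$ and $R_0$ are small and $j$ is large.

*Step 2: the metric.* Since $\mathrm{Ric}(x_0)=0$, respectively $H(x_0)=0$, we have $|\sqrt g-1|\le\kappa|x|^\alpha$. Also $T^{il}:=\sqrt g\,g^{il}-\delta^{il}=O(|x|^\alpha)$.

Let $V_0=AU_\varepsilon$. In case (I), the Gauss lemma gives $T(\nabla V_0,\nabla V_0)=(\sqrt g-1)|\nabla V_0|^2$. In case (B), we have $g^{in}=\delta^{in}$ and $g^{il}=\delta^{il}+2\mathrm{II}_{il}(a)x_n+O(|x|^2)$ for $i,l<n$. By rotational symmetry, only the trace of the second fundamental form $\mathrm{II}(a)$ survives integration.

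In both cases, therefore, $|\int_{\mathbb B}T(\nabla V_0,\nabla V_0)|\le\kappa\omega^2$. The same holds for $V$, because $|\nabla V-\nabla V_0|=o(|V|/\varrho)$. Moreover,
$$\int_{\mathbb B}|x|^\alpha\big(|\nabla V||\nabla\phi|+|\nabla\phi|^2\big)\le CR^{\alpha/2}\omega t+CR^\alpha t^2,\qquad \int_{\mathbb B}|x|^\alpha|v|^s\le C(\omega^2+t^2).$$
Together with (3.1), this gives
$$\int_M|\nabla v|^2\ge S_*+ct^2-\kappa(\omega^2+t^2).$$

*Step 3: the lower order terms.* The Sobolev, trace and Hölder inequalities give $\int_{\mathbb B}\phi^2\le CR^2t^2$ and $\int_{\{x_n=0,\,|x|<2R\}}\phi^2\le CRt^2$. In case (I) it follows that $\int qv^2\ge c\omega^2-\kappa t^2$.

In case (B) we have $|\int qv^2|\le\kappa(\omega^2+t^2)$, and
$$\int_{\{x_n=0,\,|x|<2R\}}V^2\ge c\,\varepsilon^{n-2}\int_0^{2R}\varrho^{4-2n}r^{n-2}dr\ge c\,\varepsilon^{n-2}\int_0^{2R}\varrho^{3-2n}r^{n-1}dr\ge c\,\omega^2 .$$
Hence $\int_{\partial M}\beta v^2\ge c\omega^2-\kappa t^2$.

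Now fix $O$ and $R_0$ small. In both cases we obtain $Q(v)-S_*\ge c(\omega^2+t^2)$.

*Step 4: conclusion.* We have $\varepsilon^{2-n}\omega^2\asymp\int_{\mathbb B}\varrho^{\alpha+2-2n}dx$. This tends to infinity because $n\ge\alpha+2$. So $\varepsilon^{(n-2)/2}=o(\omega)$. The lemma now follows from the bounds
$$\|v\|_2\le C(\omega+t),\qquad \|v\|_{L^s(M\setminus B(p,R/2))}\le C_R\,\varepsilon^{\frac{n-2}2}+Ct,\qquad \int|v|^{s-1}\le C\varepsilon^{\frac{n-2}2}+Ct^{s-1},$$
since $s-1>1$. ∎

## 4. An energy barrier

### Fibres

Triangulate $N$ smoothly. Send the vertices to distinct points of the curve $(t,t^2,\dots,t^{d-1})$ and extend affinely on simplices. This gives a continuous map
$$f:N\to\mathbb R^{d-1}$$
of rank $d-1$ on each $d$-simplex. Every fibre of $f$ meets each $d$-simplex in at most a segment.

Inside $O$, and inside one open $d$-simplex, choose a coordinate ball $\{|y|<2\}$ with $y=(y',y_d)$ on which $f$ is an injective affine function of $y'$. We identify its points with their coordinates.

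Let $\mathcal B_k$ be the barycenter space of probability measures on $N$ supported on at most $k$ points. Define the compact sets
$$Z=\{\sigma\in\mathcal B_k: f\text{ is constant on }\operatorname{supp}\sigma\},\qquad Z'=\{\sigma\in Z:\sigma\text{ has fewer than }k\text{ atoms in }N^\circ\}.$$

### Tree configurations

Let $k=2^\ell$. Index $k$-tuples by the words $i=i_1\cdots i_\ell$ in the letters $\pm1$. For each of the $k-1$ words $w$ of length less than $\ell$, choose $\theta_w\in S^{d-1}$, and put
$$p_i=\sum_{j=1}^\ell 4^{-j}\,i_j\,\theta_{i_1\cdots i_{j-1}} .$$
These points are distinct and satisfy $|p_i|<1/3$. Let $\mathcal P$ be the set of all such tuples $p=(p_i)$.

If $\bar p_w$ is the mean of the $p_i$ over the words $i$ beginning with $w$, then
$$\bar p_\emptyset=0,\qquad \bar p_{w+}-\bar p_{w-}=2\cdot4^{-|w|-1}\theta_w. \tag{4.1}$$
Conversely, these relations determine $p$. Hence $\mathcal P$ is a compact manifold diffeomorphic to $(S^{d-1})^{k-1}$. It is invariant under the automorphism group $\Gamma_0$ of the binary tree, which has order $2^{k-1}$ and acts freely by permuting the points.

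Fix $R\le R_0$ so small that, for all $p\in\mathcal P$, the closures of the balls $B(p_i,2R)$ are disjoint and meet $N$ inside $\{|y|<1\}$. Extend $y$ from $\{|y|\le1\}$ to a continuous map $Y:M\to\mathbb R^d$. Let $\chi_a=\chi(\operatorname{dist}(\cdot,a))$, where $\chi$ is continuous, takes values in $[0,1]$, equals $1$ on $[0,R]$, and vanishes on $[2R,\infty)$. Put
$$\sigma_p=\frac1k\sum_i\delta_{p_i},\qquad m_i(\mu,p)=\int\chi_{p_i}\,d\mu,\qquad b_i(\mu,p)=\int\chi_{p_i}(Y-p_i)\,d\mu .$$
Call $(\mu,p)\in\operatorname{Prob}(M)\times\mathcal P$ **balanced** if all the $m_i$ are equal and all the $b_i$ vanish. This is a closed condition.

**Proposition 4.1.** *Fix $k=2^\ell$. For every sufficiently small $\rho>0$ there is $\gamma>0$ such that the following holds whenever $u\in\Sigma$ and $(\mu_u,p)$ is balanced.*

1. *If $W(\mu_u,\sigma_p)\le\rho$, then $E(u)>k\vartheta$.*
2. *If $W(\mu_u,\sigma_p)=\rho$, then $E(u)\ge k\vartheta+\gamma$.*

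*Proof.* Since $Q(u)\ge Q(u_+)$, we may assume $u\ge0$.

*Step 1.* We prove that there are $\rho_1,c>0$ such that balanced pairs with $W(\mu_u,\sigma_p)\le\rho_1$ satisfy
$$Q(u)\ge k^{2/n}S_*+c\|u\|_2^2. \tag{4.2}$$
This implies assertion 1.

Suppose not. Then there are balanced pairs $(\mu_{u_j},p^j)$ with $p^j\to p$, $\mu_{u_j}\to\sigma_p$ and
$$Q(u_j)<k^{2/n}S_*+j^{-1}\|u_j\|_2^2. \tag{4.3}$$
In particular $u_j\rightharpoonup0$. We write $u$ for $u_j$.

Let $B_i=B(p_i,R/2)$ and $B_i'=B(p_i,R/4)$. Let $v_i$ be the $Q$-orthogonal projection of $u$ onto the space of functions vanishing outside $B_i$. These spaces are mutually orthogonal, so
$$u=\sum_iv_i+w,\qquad Q(u)=\sum_iQ(v_i)+Q(w),\qquad v_i\rightharpoonup0,\quad w\rightharpoonup0 .$$
The function $w$ solves $-\Delta w+qw=0$ in $B_i$, with the Robin condition on $B_i\cap\partial M$. Hence
$$\|w\|_{L^\infty(B_i')}\le C\|w\|_2\to0 .$$
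So every limit of $|v_i|^s$ has an atom of mass $1/k$ at $p_i$, and (T3) gives $\liminf Q(v_i)\ge k^{-2/s}S_*$. Since $1-2/s=2/n$, (4.3) and (T3) now force
$$Q(w)\to0,\qquad Q(v_i)\to k^{-2/s}S_*,\qquad |v_i|^s\to k^{-1}\delta_{p_i}.$$

Lemma 3.1 therefore applies to $v_i/\|v_i\|_s$. It shows that all terms in
$$D^2:=Q(w)+\sum_i\big(Q(v_i)-S_*\|v_i\|_s^2\big)$$
are nonnegative, that $0<D\to0$, and that $\|u\|_2=O(D)$. It also gives
$$\int_{M\setminus\bigcup B_i'}u^s+\sum_i\int_{M\setminus B_i'}|v_i|^s=O(D^s)=o(D^2)$$
and
$$\int_{B_i'}\big|u^s-|v_i|^s\big|\le C\|w\|_{L^\infty(B_i')}\int|v_i|^{s-1}+C\|w\|_s^s=o(D^2).$$

It follows that $m_i(\mu_u,p^j)=\|v_i\|_s^s+o(D^2)$ and $1=\sum_i\|v_i\|_s^s+o(D^2)$. The $m_i$ are equal, so $\|v_i\|_s^s=1/k+o(D^2)$ for each $i$. Thus
$$Q(u)=S_*\sum_i\|v_i\|_s^2+D^2=k^{2/n}S_*+(1+o(1))D^2 .$$
This contradicts (4.3).

*Step 2.* Let $\rho\le\rho_1$, and suppose that no $\gamma$ as in assertion 2 exists. Then there are balanced pairs with $W(\mu_{u_j},\sigma_{p^j})=\rho$ and $Q(u_j)\to k^{2/n}S_*$. By (4.2), $u_j\rightharpoonup0$. By (T3), a subsequence of these pairs converges to a balanced pair $(\mu,p)$ with
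$$W(\mu,\sigma_p)=\rho,\qquad \mu=\sum_x\mu_x\delta_x,\qquad \sum_xS_x\mu_x^{2/s}\le k^{2/n}S_* .$$

Put $z_i=\mu(B(p_i,R))$ and $z_0=1-\sum_iz_i$. Testing with the distance to $\operatorname{supp}\sigma_p$ gives $z_0\le\rho/R$. The common value $m$ of the $m_i$ satisfies $z_i\le m\le z_i+z_0$, so $z_i\ge1/k-2z_0$.

We have $S_x\ge S_*$ on each $B(p_i,R)$, and $S_x\ge2^{-2/n}S_*$ everywhere. Subadditivity of $z\mapsto z^{2/s}$ gives
$$k^{2/n}\ge\sum_iz_i^{2/s}+2^{-2/n}z_0^{2/s}\ge k^{2/n}(1-2kz_0)+2^{-2/n}z_0^{2/s}.$$
If $\rho$ is small, this forces $z_0=0$, because $2/s<1$.

Then $z_i=1/k$ and equality holds throughout. So $\mu$ has exactly one atom $x$ in each $B(p_i,R)$, and $S_x=S_*$ there. Thus this atom lies on $N$, and $b_i=0$ shows that it is $p_i$. Hence $\mu=\sigma_p$, which contradicts $W(\mu,\sigma_p)=\rho$. ∎

## 5. An intersection lemma

Fix $\rho<R/(2k)$ as in Proposition 4.1. Suppose that $\sigma\in\mathcal B_k$ and $W(\sigma,\sigma_p)\le2\rho$. Testing with $(R-\operatorname{dist}(\cdot,p_i))_+$ shows that $\sigma$ has exactly one atom in each $B(p_i,R)$. Consequently,
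$$\sigma\notin Z',\quad\text{and}\quad \sigma=\sigma_p\ \text{ if }(\sigma,p)\text{ is balanced}. \tag{5.1}$$

Let $K$ be the set of measures $\mu$ for which some pair $(\mu,p)$ is balanced with $W(\mu,\sigma_p)\le\rho$. Define $K'\subset K$ in the same way with $W(\mu,\sigma_p)=\rho$. Both sets are compact, and $K'\cap\mathcal B_k=\emptyset$ by (5.1). Fix $\eta\in(0,\rho)$ smaller than the distance from $K'$ to $\mathcal B_k$.

**Lemma 5.1.** *Let $h:\mathcal B_k\times[0,1]\to\operatorname{Prob}(M)$ be continuous. Suppose that $W(h(\sigma,0),\sigma)\le\eta$ for $\sigma\in Z$, and that $h$ avoids $K$ on $(Z'\times[0,1])\cup(Z\times\{1\})$. Then $h(Z\times[0,1])$ meets $K'$.*

*Proof.* Suppose not. Extend $h$ to $\tau\in[-1,0]$ by $h(\sigma,\tau)=(1+\tau)h(\sigma,0)-\tau\sigma$. By (5.1) and the choice of $\eta$, the extended map avoids $K'$ on $Z\times[-1,1]$ and avoids $K$ on $Z'\times[-1,1]$.

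Let $X$ be the manifold of triples $(a,t,p)$, where $a$ is a $k$-tuple of distinct points of $N^\circ$, $t$ lies in the open $(k-1)$-simplex, and $p\in\mathcal P$. Write $\sigma=\sum t_i\delta_{a_i}$ and $\mu=h(\sigma,\tau)$. On the open set
$$\mathcal U=\{W(\mu,\sigma_p)<\rho\}\subset X\times[-1,1]$$
define
$$\Phi=\big([f(a_i)]_i,\ [m_i(\mu,p)]_i,\ (b_i(\mu,p))_i\big)\ \in\ \mathbb V:=\frac{(\mathbb R^{d-1})^k}{\text{diagonal}}\oplus\frac{\mathbb R^k}{\text{diagonal}}\oplus(\mathbb R^d)^k .$$
Both $X$ and $\mathbb V$ have dimension $dk+(k-1)+(d-1)(k-1)$.

The group $\Gamma=\mathfrak S_k\times\Gamma_0$ acts freely on $X$: the first factor permutes the pairs $(a_i,t_i)$, and the second permutes the $p_i$. The map $\Phi$ is equivariant if $\mathfrak S_k$ acts on the first summand of $\mathbb V$ and $\Gamma_0$ acts on the other two. So $\Phi$ defines a section of a vector bundle over $\mathcal U/\Gamma$.

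*The zero set is compact and misses $\{\tau=1\}$.* A sequence of zeros has a subsequence converging in the product of $N^k$, the closed simplex, $\mathcal P$ and $[-1,1]$. In the limit, $\sigma\in Z$, the pair $(\mu,p)$ is balanced, and $W(\mu,\sigma_p)\le\rho$. Our assumptions give $W(\mu,\sigma_p)<\rho$, $\sigma\notin Z'$ and $\tau\ne1$. So the limit is a zero in $\mathcal U$.

*The zeros at $\tau=-1$ form one orbit.* There $\mu=\sigma$, so $\sigma=\sigma_p$ by (5.1). Thus $a$ is a permutation of $p$ and $t_i=1/k$. By (4.1), the $f(p_i)$ are all equal exactly when every $\theta_w$ is $\pm(0,\dots,0,1)$. There are therefore $k!\,2^{k-1}=|\Gamma|$ zeros.

*These zeros are nondegenerate.* Near a zero with $a=p$, up to a linear isomorphism of $\mathbb V$,
$$\Phi(\cdot,-1)=\big([a_i'],\ [t_i],\ (t_i(a_i-p_i))\big).$$
A vector in the kernel of the derivative has $\dot t=0$ and $\dot a=\dot p$, and all the $\dot p_i'$ are equal. By (4.1), $\dot\theta_w'=0$ for all $w$. Since $\dot\theta_w$ is tangent to the sphere at a pole, it vanishes.

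A generic smooth perturbation of the section now has as its zero set a compact one-manifold with an odd number of boundary points. This is impossible. ∎

## 6. Test functions

**Proposition 6.1.** *There are constants $C>0$ and $c_1\in(0,\frac12]$ such that the following holds for all large $k$. Let $\varepsilon_k=k^{-1-1/n}$. There is a continuous map $(\sigma,\varepsilon)\mapsto u_{\sigma,\varepsilon}$ from $\mathcal B_k\times(0,\varepsilon_k]$ to $\Sigma$ such that:*

1. *$W(\mu_{u_{\sigma,\varepsilon}},\sigma)\to0$ as $\varepsilon\to0$, uniformly in $\sigma$;*
2. *$E(u_{\sigma,\varepsilon})\le k\vartheta+Ck\varepsilon|\log\varepsilon|$;*
3. *$E(u_{\sigma,\varepsilon})\le k\vartheta-c_1+Ck\varepsilon|\log\varepsilon|$ if $\sigma\in Z'$, or if $\sigma\in Z$ and $\varepsilon=\varepsilon_k$.*

*Proof. Step 1: one bubble.* For $a\in M$ let $r=\operatorname{dist}(\cdot,a)$ and $\psi=\psi_{a,\varepsilon}=\chi_0(r)U_\varepsilon(r)$. Here $\chi_0$ is a fixed smooth nonincreasing cutoff, equal to $1$ near $0$ and supported below the injectivity radius.

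Since $\Delta r=(n-1)/r+O(r)$ and $r|\psi'|\le CU_\varepsilon$, we have $-\Delta\psi=S\psi^{s-1}+O(U_\varepsilon)$.

Let $x\in\partial M$ lie in the support of $\psi$. Expand a defining function of $M$ along the geodesic from $x$ to $a$. Since $a\in M$, this gives $\partial_\nu r\ge-Cr$ at $x$. As $\psi'\le0$, it follows that $\partial_\nu\psi\le CU_\varepsilon$. Integration by parts yields
$$Q(\psi)\le S\int_M\psi^s+C\int_MU_\varepsilon^2+C\int_{\partial M}U_\varepsilon^2\le S\int_M\psi^s+C\varepsilon|\log\varepsilon| .$$
In normal coordinates one also finds
$$c\le\int_M\psi^s\le1+C\varepsilon\quad(a\in M),\qquad \int_M\psi^s\le\tfrac12+C\varepsilon\quad(a\in\partial M). \tag{6.1}$$

Let $\varphi_{a,\varepsilon}>0$ be the first eigenfunction of the weighted problem
$$Q(\varphi,\zeta)=\Lambda\int\psi^{s-2}\varphi\zeta\quad\text{for all }\zeta\in H^1(M),\qquad \|\varphi\|_s=1. \tag{6.2}$$
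Using $\psi$ in the Rayleigh quotient gives $\Lambda\le S(1+C\varepsilon|\log\varepsilon|)$. The first eigenvalue is simple. So by elliptic estimates $\varphi_{a,\varepsilon}$ depends continuously on $(a,\varepsilon)$ in $C^1(M)$. By Hopf's lemma it is positive up to the boundary.

Suppose $\varepsilon\to0$ and $a\to a_0$. Then $\varphi$ is bounded in $H^1$ and $\psi^{s-2}\to0$ in $L^{2n/(n+2)}$. Hence (6.2) gives $\varphi\rightharpoonup0$. If $\zeta$ is smooth and vanishes near $a_0$, then
$$Q(\zeta\varphi)=\Lambda\int\psi^{s-2}\zeta^2\varphi^2+\int|\nabla\zeta|^2\varphi^2\to0 .$$
Thus $W(\varphi_{a,\varepsilon}^s\,dv_g,\delta_a)\to0$ as $\varepsilon\to0$, uniformly in $a$.

*Step 2: superposition.* For $\sigma=\sum t_i\delta_{a_i}$ define
$$u=u_{\sigma,\varepsilon}=\Big(\int\varphi_{a,\varepsilon}^s\,d\sigma(a)\Big)^{1/s}=\Big(\sum_it_i\varphi_i^s\Big)^{1/s}.$$
This is a continuous map into $\Sigma$, and assertion 1 follows from Step 1.

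Put $w_i=t_i\varphi_i^s/u^s$ and $\xi_i=\nabla\log\varphi_i$. Then $\sum w_i=1$ and $\xi:=\nabla\log u=\sum w_i\xi_i$. The functions $\zeta_i=w_iu^2/\varphi_i$ satisfy $\sum\varphi_i\zeta_i=u^2$ and
$$\sum_i\nabla\varphi_i\cdot\nabla\zeta_i=|\nabla u|^2+(s-1)u^2\sum_iw_i|\xi_i-\xi|^2\ge|\nabla u|^2 .$$
Therefore
$$Q(u)\le\sum_iQ(\varphi_i,\zeta_i)=\sum_i\Lambda_i\int w_i\psi_i^{s-2}u^2 .$$
By Hölder's inequality,
$$E(u)\le(1+C\varepsilon|\log\varepsilon|)\int_M\max_i\psi_i^s, \tag{6.3}$$
with $C$ independent of $k$. Bound the maximum by the sum and use (6.1). This gives assertion 2, and assertion 3 for $\sigma\in Z'$.

*Step 3: interaction.* Let $\sigma\in Z$ have $k$ atoms, and let $\varepsilon=\varepsilon_k$. A fibre of $f$ is covered by a bounded number of arcs of bounded length. For large $k$ it can therefore be partitioned into at most $k/2$ sets of diameter at most $r_k=C/k$.

Pair off the atoms inside each of these sets. We obtain at least $k/4$ disjoint pairs of atoms at distance at most $r_k$. For each such pair $a,a'$,
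$$\int_M\min(\psi_a^s,\psi_{a'}^s)\ge\operatorname{vol}B(a,r_k)\;U_{\varepsilon_k}(2r_k)^s\ge c\,(k\varepsilon_k)^n=\frac ck .$$
Hence $\int\max_i\psi_i^s\le\sum_i\int\psi_i^s-c/4$. Now (6.3) completes the proof. ∎

## 7. Proof of Theorem B

Write $\mathcal E(z)=S^{-n/2}\int z^s$.

**Lemma 7.1.** *Suppose that $E|_\Sigma$ has a Palais–Smale sequence at level $c$. Then $2c-2\mathcal E(z)\in\mathbb Z$ for some $z$ that is either zero or a solution of (1.2).*

*Proof.* This is Struwe's quantization [St] in our setting. The sequence satisfies $Q(u_j,\cdot)-Q(u_j)\int(u_j)_+^{s-1}(\cdot)\to0$ in $(H^1)^*$. Testing with $(u_j)_-$ shows that $(u_j)_-\to0$ in $H^1$. So the functions $z_j=Q(u_j)^{1/(s-2)}(u_j)_+$ satisfy
$$Q(z_j,\cdot)-\int z_j^{s-1}(\cdot)\to0\ \text{ in }(H^1)^*,\qquad \mathcal E(z_j)\to c. \tag{7.1}$$
A weak limit $z\ge0$ is a weak solution. It is either zero or smooth and positive [Ch].

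Apply (T3), and test (7.1) with $\zeta z_j$, where the cutoff $\zeta$ shrinks to a point $x$. This gives $\pi(\{x\})=\mu_x$. So every nonzero $\mu_x$ is at least $S_x^{n/2}$, and there are finitely many atoms. It remains to prove that $2\mu_x\in S^{n/2}\mathbb Z$.

Take normal or Fermi coordinates at an atom $x$, and reflect evenly if $x\in\partial M$. Let $y_j=\zeta(z_j-z)$, where the cutoff $\zeta$ isolates $x$. Then $y_j\to0$ in $L^2$, and $|y_j|^s$ tends to $\mu_x\delta_0$ or, in the boundary case, to $2\mu_x\delta_0$.

Each profile $V$ in (T4) therefore has $\varepsilon_j\to0$ and $b_j\to0$. The rescalings of $\zeta z$ tend weakly to zero, so $V\ge0$. Test (7.1) with rescaled functions from $C_c^\infty(\mathbb R^n)$, adding their reflections if $x\in\partial M$. The lower order terms vanish in the limit, and we get $-\Delta V=V^{s-1}$ on $\mathbb R^n$. By (T1), each profile contributes $S^{n/2}$. ∎

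**The min-max.** Let $e_k=Ck\varepsilon_k|\log\varepsilon_k|$, with $C$ from Proposition 6.1. Then $e_k=O(k^{-1/n}\log k)\to0$. Fix a large $k=2^\ell$ with $e_k<c_1$, and take $\rho,\gamma,\eta$ from Sections 4 and 5. Choose $\varepsilon_0<\varepsilon_k$ so small that
$$W(\mu_{u_{\sigma,\varepsilon_0}},\sigma)\le\eta,\qquad E(u_{\sigma,\varepsilon_0})\le k\vartheta+\gamma/2\qquad\text{for all }\sigma\in\mathcal B_k .$$

Put $F_0(\sigma,\tau)=u_{\sigma,(1-\tau)\varepsilon_0+\tau\varepsilon_k}$. Let $\mathcal F$ be the set of continuous maps $F:\mathcal B_k\times[0,1]\to\Sigma$ that agree with $F_0$ on
$$A_0=(Z'\times[0,1])\cup(Z\times\{0,1\}).$$
Define
$$L_k=\inf_{F\in\mathcal F}\ \max_{Z\times[0,1]}E\circ F .$$

On $(Z'\times[0,1])\cup(Z\times\{1\})$ we have $E\circ F_0<k\vartheta$. So by Proposition 4.1(1), Lemma 5.1 applies to $h=\mu_F$ for every $F\in\mathcal F$. Propositions 4.1(2) and 6.1(2) then give
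$$\max_{A_0}E\circ F_0<k\vartheta+\gamma\le L_k\le k\vartheta+e_k .$$
The set $\Sigma$ is a complete $C^2$ Hilbert manifold. The min-max principle [Gh, Chapter 3] therefore provides a Palais–Smale sequence at level $L_k$.

Since $2k\vartheta\in\mathbb Z$ and $2e_k<1$, the fractional part of $2L_k$ lies in $(0,2e_k]$. By Lemma 7.1 there is a solution $z_k$ of (1.2) such that
$$\text{the fractional part of }2\mathcal E(z_k)\text{ lies in }(0,2e_k].$$
As $e_k\to0$, a subsequence of these solutions has pairwise distinct energies.

**Blow-up.** Suppose that a further subsequence is uniformly bounded. Then we may assume that it converges in $C^{2,1/2}(M)$ to some $z$. Coercivity bounds the energies away from zero, so $z$ is a positive solution.

Near $z$ the equation is real analytic, and its linearization is self-adjoint and Fredholm. By Lyapunov–Schmidt reduction, nearby solutions $u$ correspond to critical points of a real analytic function of finitely many variables, with critical values $\frac1n\int u^s$. By the Łojasiewicz gradient inequality, all solutions close to $z$ have the same energy as $z$. This is a contradiction, and Theorem B is proved. ∎

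To obtain part 2 of Theorem A, take $M=\overline\Omega$, $q=\lambda$ and $\beta=0$. Condition (I) holds if $n\ge4$. Condition (B) holds if $H<0$ somewhere.

## 8. Mean convex domains in $\mathbb R^3$

We now prove part 1 of Theorem A. The notation of this section is independent of the previous ones.

Let $G$ be the Neumann Green function of $-\Delta+1$ on $\Omega\subset\mathbb R^3$. We use the standard estimates
$$G(x,z)\asymp|x-z|^{-1},\qquad |\nabla_xG|\le C|x-z|^{-2},\qquad |\nabla_x\nabla_zG|\le C|x-z|^{-3}. \tag{8.1}$$
If the origin lies on $\partial\Omega$, then also
$$\nabla_xG(x,0)=-\frac{x}{2\pi|x|^3}+O(|x|^{-3/2}), \tag{8.2}$$
uniformly in the choice of origin. Indeed, $x\cdot\nu=O(|x|^2)$ on $\partial\Omega$. So $J=G(\cdot,0)-(2\pi|x|)^{-1}$ solves a Neumann problem whose interior and boundary data are $O(|x|^{-1})$, with derivatives $O(|x|^{-2})$. Green's representation gives $|J|\le C(1+|\log|x||)$. Rescaled Schauder estimates then give (8.2).

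Assume $H\ge0$. Suppose that $u=u_j$ are nonconstant solutions of (1.1) with $\lambda=\lambda_j\to0$. We pass to subsequences freely.

### Step 1: the highest bubble

If $u$ stays bounded, it converges uniformly to a nonnegative Neumann solution of $-\Delta u=u^5$, which must be zero. Let $\bar u$ be the mean of $u$. Testing with $u-\bar u$ gives
$$\int|\nabla u|^2\le5(\max u)^4\int(u-\bar u)^2 .$$
For large $j$ this contradicts the Poincaré inequality. Hence $\varepsilon:=(\max u)^{-2}\to0$.

Rescale by $\varepsilon$ at a maximum point and apply (T1), after reflection if the limit domain is a half-space. The distance from the maximum point to $\partial\Omega$ is then either $\gg\varepsilon$ or $o(\varepsilon)$. In the first, *interior* case, put the origin at the maximum point. In the second, *boundary* case, put it at the nearest boundary point. In both cases,
$$\varepsilon^{1/2}u(\varepsilon x)\to U(x)=(1+|x|^2/3)^{-1/2}$$
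uniformly on bounded sets. Note that $|x|U<\sqrt3$ and $\int_{\mathbb R^3}U^5=4\pi\sqrt3$. Elliptic estimates also give $|\nabla u|\le C\varepsilon^{-3/2}$.

We have $u=\int G(\cdot,z)F(z)\,dz$ with $F=u^5+(1-\lambda)u$. Therefore
$$\min u\ge c\int u=\frac c\lambda\int u^5\ge\frac c\lambda\,\varepsilon^{1/2}.$$
It follows that
$$\rho=\min\{|x|:x\in\overline\Omega,\ |x|u(x)\ge2\varepsilon^{1/2}\}$$
is well defined, with $\rho\to0$ and $\rho/\varepsilon\to\infty$.

Put $r=\rho$ in the boundary case and $r=\min(\rho,\operatorname{dist}(0,\partial\Omega))$ in the interior case. Then $r\to0$, $r/\varepsilon\to\infty$, and
$$u\le\frac{C\varepsilon^{1/2}}{\varepsilon+|x|}\quad\text{on }\Omega_r:=\Omega\cap B_r. \tag{8.3}$$

### Step 2: the limit at scale $r$

Write $u=u_1+u_2+u_3$, where
$$u_1=\int_{\Omega_r}Gu^5,\qquad u_2=(1-\lambda)\int_{\Omega_r}Gu,\qquad u_3=\int_{\Omega\setminus\Omega_r}GF .$$
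Set $v(x)=r\varepsilon^{-1/2}u(rx)$, and define $v_1,v_2,v_3$ in the same way. The domains $\Omega/r$ converge to $\Omega_\infty$, which is $\mathbb R^3$ or a half-space. All rescaled sets below are intersected with $\overline\Omega/r$.

*The term $v_1$.* By (8.1) and (8.3), $0\le v_1\le C/|x|$. The function $v_1$ solves the Neumann problem for
$$-\Delta v_1+r^2v_1=(\varepsilon/r)^2v^5\,\mathbf 1_{B_1}.$$
The right side tends to zero uniformly away from $0$. By dominated convergence, its integral tends to $4\pi\sqrt3$ in the interior case and to $2\pi\sqrt3$ in the boundary case. Reflection and Liouville's theorem give
$$v_1\to\frac{\sqrt3}{|x|}+h_1$$
locally in $C^1$ away from $0$, up to the boundary. Here $h_1=\sqrt3/|x-x^*|$ if $\Omega_\infty$ is a half-space with $0$ in its interior, where $x^*$ is the mirror image of $0$. Otherwise $h_1=0$.

*The term $v_2$.* By (8.1) and (8.3),
$$0\le u_2\le C\varepsilon^{1/2}r\ \text{ on }\Omega,\qquad |\nabla u_2|\le C\varepsilon^{1/2}/|x|\ \text{ on }\Omega_r. \tag{8.4}$$
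So $v_2\to0$ uniformly, and $\nabla v_2\to0$ on $\{|x|=\frac12\}$.

*The term $v_3$.* By (8.1), $v_3\asymp v_3(0)$ on $B_{3/4}$. Also $v_3\le v\le4$ on $\{|x|=\frac12\}$. Thus $v_3$ is bounded on $B_{3/4}$. There it solves $-\Delta v_3+r^2v_3=0$, with the Neumann condition on the boundary of $\Omega/r$. Hence it converges in $C^1(B_{2/3})$ to a harmonic function $h_3\ge0$, which extends evenly in the boundary case. In particular,
$$|\nabla u_3|\le C\varepsilon^{1/2}r^{-2}\quad\text{on }\Omega_{r/2}. \tag{8.5}$$

### Step 3: the Pohozaev identity

We prove that $h_1(0)+h_3(0)\le0$. The vector field
$$X=(x\cdot\nabla u+\tfrac12u)\nabla u-\big(\tfrac12|\nabla u|^2-\tfrac16u^6+\tfrac\lambda2u^2\big)x$$
has divergence $-\lambda u^2$. Therefore
$$P:=\int_{\Omega\cap\partial B_{r/2}}X\cdot\frac x{|x|}=-\lambda\int_{\Omega_{r/2}}u^2+\int_{\partial\Omega\cap B_{r/2}}(x\cdot\nu)\big(\tfrac12|\nabla u|^2-\tfrac16u^6+\tfrac\lambda2u^2\big).$$

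By Step 2, $rP/\varepsilon$ converges to the corresponding flux of the harmonic function $\sqrt3/|x|+h_1+h_3$, without the terms $u^6$ and $\lambda u^2$. That flux does not depend on the radius. Letting the radius tend to zero, we find
$$\frac{rP}{\varepsilon}\to-c_0\big(h_1(0)+h_3(0)\big),$$
with $c_0=2\pi\sqrt3$ in the interior case and $c_0=\pi\sqrt3$ in the boundary case. Since $r\to0$, it suffices to prove $P\ge-C\varepsilon$.

By (8.3), the volume term is $O(\varepsilon)$. In the interior case there is no boundary term, and we are done.

In the boundary case, $|x\cdot\nu|\le C|x|^2$. So the boundary terms containing $u^6$ and $u^2$ are $O(\varepsilon)$, and so is the gradient term over $\{|x|\le\varepsilon\}$.

Let $m=\int_{\Omega_r}u^5=O(\varepsilon^{1/2})$, and let $\varepsilon\le|x|\le r/2$. By (8.1) and (8.3),
$$|\nabla u_1(x)-m\nabla_xG(x,0)|\le C\int_{|z|<|x|/2}\frac{|z|}{|x|^3}u^5+C\int_{|x|/2\le|z|<r}\Big(\frac1{|x-z|^2}+\frac1{|x|^2}\Big)u^5\le\frac{C\varepsilon^{3/2}}{|x|^3}.$$
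Combining this with (8.2), (8.4) and (8.5), we get
$$|\nabla u|^2=\frac{m^2}{4\pi^2|x|^4}+O\Big(\frac{\varepsilon}{|x|^4}\Big(\frac\varepsilon{|x|}+|x|^{1/2}+\frac{|x|^2}{r^2}\Big)\Big).$$
The error term, multiplied by $|x|^2$ and integrated over $\partial\Omega\cap\{\varepsilon\le|x|\le r/2\}$, is $O(\varepsilon)$.

In principal coordinates at the origin, $x\cdot\nu=\frac12(\kappa_1x_1^2+\kappa_2x_2^2)+O(|x|^3)$. Hence
$$\int_{\partial\Omega\cap\{\varepsilon\le|x|\le r/2\}}\frac{x\cdot\nu}{|x|^4}=\pi H(0)\log\frac r\varepsilon+O(1)\ge-C .$$
This is the only place where $H\ge0$ is used. We conclude that $P\ge-C\varepsilon$.

Since $h_1,h_3\ge0$, it follows that $h_1=0$ and $v_3(0)\to0$. The vanishing of $h_1$ excludes $r=\operatorname{dist}(0,\partial\Omega)$ for large $j$. So $r=\rho$.

### Step 4: the contradiction

Let $\tilde F=(\varepsilon/r)^2v^5+(1-\lambda)r^2v$ on $\{|z|>1\}$, and let $\tilde F=0$ elsewhere. By (8.1) and Step 3,
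$$v_3(x)\asymp\int\frac{\tilde F(z)}{|x-z|}\,dz,\qquad \int\frac{\tilde F(z)}{|z|}\,dz\to0 .$$
Since $u\le\varepsilon^{-1/2}$ on all of $\Omega$, we have $v\le r/\varepsilon$. Hence $\tilde F\le v^3+v$.

Let $T=\max_{|x|\le2}(2-|x|)v_3(x)$ be attained at $y$. Put $t=(2-|y|)/2\in(0,1]$, so that $v_3(y)=T/(2t)$. On $B_t(y)\setminus B_1$ we have $v_1+v_2\le C$ and $v_3\le T/t$. Thus $v\le L:=(C+T)/t$ there, where we take $C\ge1$. It follows that $\tilde F\le2L^3$ on $B_t(y)$, and so
$$\int_{B_t(y)}\frac{\tilde F}{|y-z|}\le C\|\tilde F\|_{L^\infty(B_t(y))}^{1/3}\|\tilde F\|_{L^1(B_2)}^{2/3}=o(1)\,L .$$
Outside $B_t(y)$ we have $|y-z|\ge t|z|/3$, so the rest of the integral is $o(1)/t$.

Therefore $T\le o(1)(C+T)$, which gives $T\to0$. Consequently $v=v_1+v_2+v_3\to\sqrt3$ uniformly on $\{|x|=1\}$. But $r=\rho$, so $v\ge2$ at some point of this sphere. This contradiction completes the proof of Theorem A. ∎
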